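\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{Step}{Step}[section]

\newcommand{\R}{{\mathbb R}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\al}{\alpha}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Critical Hamiltonian Systems]
{Compactness for Critical Hamiltonian Systems on Closed Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract} On a closed Riemannian manifold of dimension $n\ge3$ we study the system
$$\Delta_gu+hu=v^p\ ,\quad \Delta_gv+kv=u^q\ ,$$
where $(p,q)$ is any point of the critical hyperbola. We attach to the system a function $\cM$. Depending on $(n,p,q)$, it is either a combination of the scalar curvature and the potentials, or the mass of a pair of Green's functions. When $\cM>0$ we prove a priori bounds for all positive solutions, with no assumption on their energy. This extends the compactness theorems of Li--Zhu and Druet to the whole hyperbola. Existence and uniqueness results follow. The condition is sharp: if $\min(p,q)>3/(n-2)$, arbitrarily small perturbations of the potentials produce blow-up at any zero of $\cM$.
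\end{abstract}

\maketitle

\tableofcontents

Throughout the paper $(M,g)$ is a closed connected smooth Riemannian manifold of dimension $n\ge3$, with scalar curvature $S_g$ and Laplacian $\Delta_g=-\dv_g\nabla$. Given $h,k\in C^0(M)$, we are interested in the positive solutions of the Lane--Emden system
\begin{equation}\label{Sys}
\begin{cases}
\Delta_gu+h(x)u=v^p\\
\Delta_gv+k(x)v=u^q
\end{cases}
\end{equation}
in $M$, when the exponents $p,q>0$ lie on the critical hyperbola
\begin{equation}\label{Hyp}
\frac1{p+1}+\frac1{q+1}=\frac{n-2}n\ .
\end{equation}
We order the equations so that $p\le q$. Thus $\frac2{n-2}<p\le\frac{n+2}{n-2}$. Solutions belong to $W^{2,s}(M)$ for all finite $s$. The system is variational, of Hamiltonian type, when $h=k$, but we do not assume this. When $h=k$ and $p=q$, it contains the Yamabe type equation
\begin{equation}\label{Yam}
\Delta_gu+h(x)u=u^{\frac{n+2}{n-2}}\ .
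\end{equation}

The compactness problem asks for which potentials the positive solutions are a priori bounded. For the Yamabe equation it was raised by Schoen \cite{Sch}; see \cite{KMS,BM} for its solution. For \eqref{Yam}, the work of Li and Zhu \cite{LZ} and Druet \cite{Dru} gives a priori bounds if $n\ge4$ and $h<\frac{n-2}{4(n-1)}S_g$, or if $n=3$ and the Green's function of $\Delta_g+h$ has positive mass. Gradient systems in which all components share the exponent $\frac{n+2}{n-2}$ are treated in Druet and Hebey \cite{DH2}. As far as we know, the problem was open for \eqref{Sys} at every point of the hyperbola with $p\ne q$ and $p\neq1$, even for solutions of bounded energy. At these points the system is not conformally invariant, its nonlinearity may fail to be Lipschitz, and for $p\le\frac n{n-2}$ the two components of a bubble decay at different rates.

\medskip We extend the theorems of Li--Zhu and Druet to the whole hyperbola, in every dimension. The answer is expressed through a function $\cM_{h,k}$ on $M$. If $n\ge4$ and $p\ge\frac4{n-2}$, then
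$$\cM_{h,k}=c_{n,p}S_g-\theta h-(1-\theta)k\ ,$$
with constants defined in Section \ref{Prel}. In the remaining cases $\cM_{h,k}$ is a mass, defined in Section \ref{Mass}. Sections \ref{Point} and \ref{Poho} describe a solution in a region where it is dominated by one bubble. The main result, Theorem \ref{ThmComp} in Section \ref{Comp}, states that $\cM_{h,k}>0$ implies a priori bounds, and that these persist under $C^0$-perturbations of the potentials. In Section \ref{Exist} we deduce that positive solutions exist, and that they are constant when the potentials are small constants. Section \ref{Blow} shows that the hypothesis of Theorem \ref{ThmComp} is also necessary for its conclusion when $p>\frac3{n-2}$. For smaller $p$ we prove sharpness only in the presence of a symmetry.

\section{Ground states and preliminary remarks}\label{Prel}

We write $\Delta$ for the Euclidean Laplacian, with the same sign convention as above, $\omega$ for the volume of the unit $(n-1)$-sphere, and $\Gamma(y)=\frac{1}{(n-2)\omega}|y|^{2-n}$. We set
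$$a=\frac n{q+1}\ ,\quad b=\frac n{p+1}\ ,\quad \gamma=\min\big(n-2,(n-2)p-2\big)\ ,\quad \kappa=\gamma(n-2-\gamma)\ .$$
By \eqref{Hyp} we have $a+b=n-2$, $bp=a+2$, $aq=b+2$, $pq>1$ and $\gamma>0$. Moreover $\kappa>0$ exactly when $p<\frac n{n-2}$. In that case $\gamma=(p+1)a$ and $q\gamma=n+2(p+1)$.

The limit system
\begin{equation}\label{LE}
\Delta U=V^p\ ,\quad \Delta V=U^q\quad\hbox{in }\R^n
\end{equation}
has a positive, radial and decreasing ground state $(U,V)$, by Lions \cite{Lio}. We normalize it by $U(0)=1$. We use three known results about it, all valid on the whole hyperbola.

\medskip (F1) (Hulshof and Van der Vorst \cite{HV}.) As $r=|y|\to\infty$, the functions $r^{n-2}V$ and $r^\gamma U$ have finite positive limits, except that $r^\gamma U$ must be replaced by $r^\gamma U/\log r$ if $p=\frac n{n-2}$.

\medskip (F2) (Guo, Hu, Peng and Yuan \cite{GHPY}.) Every positive classical solution of \eqref{LE} equals $\big(\lambda^{-a}U(\frac{y-z}\lambda),\lambda^{-b}V(\frac{y-z}\lambda)\big)$ for some $\lambda>0$ and $z\in\R^n$.

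\medskip (F3) (Frank, Kim and Pistoia \cite{FKP}.) The solutions of the linearization of \eqref{LE} at $(U,V)$ which tend to $0$ at infinity are spanned by $(rU'+aU,rV'+bV)$ and the pairs $(\partial_jU,\partial_jV)$, $1\le j\le n$.

\medskip We need (F2) only in Step \ref{Step1}, and (F3) only in Section \ref{Blow}. From (F1) and the radial form of \eqref{LE} we get that $U^q\le C(1+r)^{-n-2}$ and that, as $r\to\infty$,
\begin{equation}\label{Lim}
\frac{rU'}U\to-\gamma\ ,\quad \frac{rV'}V\to2-n\ ,\quad \frac{r^2V^p}U\to\kappa\ ,\quad \frac{r^2U^q}V\to0\ .
\end{equation}
Let $(W,\Phi)$ be either $(U,V^p)$ or $(V,U^q)$. Then $W=\Gamma*\Phi$, the function $r^{n-2}W$ is increasing, and there is $\nu\in(0,1)$ such that
\begin{equation}\label{Dec}
(1+r)^2\Phi+(1+r)|W'|\le CW\ ,\qquad W(Lr)\le L^{-\nu}W(r)\ \hbox{ for }L,r\ge1\ .
\end{equation}

We call $(h,k)$ {\it admissible} if $\Delta_g+h$ and $\Delta_g+k$ are both coercive. Testing against first eigenfunctions shows that this is necessary for \eqref{Sys} to have a positive solution. If $\Delta_g+h$ is coercive, its Green's function $G_h$ satisfies
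\begin{equation}\label{Green}
C^{-1}\le d_g^{\,n-2}G_h\le C\ ,\qquad (n-2)\omega\, d_g^{\,n-2}G_h\to1\ \hbox{ as }d_g\to0\ ,
\end{equation}
uniformly on $M\times M$ and locally uniformly in $h\in C^0(M)$. For smooth $h$ see \cite[Appendix A]{DHR}. The general case follows by comparison with smooth potentials. We write $G_h*f=\int_MG_h(\cdot,z)f(z)dv_g(z)$.

\medskip Assume for the rest of this section that $\gamma\ge2$, which means that $n\ge4$ and $p\ge\frac4{n-2}$. Put
$$F(u,v)=\frac{u^{q+1}}{q+1}+\frac{v^{p+1}}{p+1}\ ,\qquad I(R)=\int_{|y|<R}UV\,dy\ .$$
(These two notations are also used when $\gamma<2$.) By (F1), as $R\to\infty$,
\begin{equation}\label{Slow}
R^nU(R)V(R)=o(I(R))\ ,\qquad I(\lambda R)/I(R)\to1\ \hbox{ for all }\lambda>0\ .
\end{equation}
We define
\begin{equation}\label{Const}
\begin{split}
c_{n,p}&=\lim_{R\to\infty}\frac1{n(n+2)I(R)}\int_{|y|<R}r^2U'V'\,dy\ ,\\
\theta&=\lim_{R\to\infty}\frac{-1}{2I(R)}\int_{|y|<R}U(rV'+bV)\,dy\ .
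\end{split}
\end{equation}
If $\gamma>2$ all these integrals converge. If $\gamma=2$ then $I(R)\to\infty$, and \eqref{Lim} gives $c_{n,p}=\frac{2(n-2)}{n(n+2)}$ and $\theta=\frac a2$. In both cases $c_{n,p}>0$. We set
\begin{equation}\label{DefM1}
\cM_{h,k}=c_{n,p}S_g-\theta h-(1-\theta)k\qquad(\gamma\ge2)\ .
\end{equation}
Two identities will be needed:
\begin{equation}\label{Ident}
\begin{split}
\int_{|y|<R}V(rU'+aU)\,dy&=\big(-2(1-\theta)+o(1)\big)I(R)\ ,\\
\int_{|y|<R}r^2\big(U'V'-F(U,V)\big)\,dy&=\big(6n\,c_{n,p}+o(1)\big)I(R)\ .
\end{split}
\end{equation}
The first is obtained by integrating $(r^nUV)'$. The second is obtained by integrating
$$\big(r^{n+2}(U'V'+F)\big)'=r^{n+1}\big((n+2)F-(n-4)U'V'\big)\ ,$$
which follows from \eqref{LE}. The boundary terms are $o(I(R))$ by \eqref{Dec} and \eqref{Slow}.

\medskip\noindent{\bf Remark 1.1:} Testing \eqref{LE} against $r^2V$ and $r^2U$ and using \eqref{Ident}, one finds
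$$c_{n,p}=\frac{ab+a\theta+b(1-\theta)}{n(n-1)}\ .$$
If $p=q$, then $\theta=\frac12$ and $c_{n,p}=\frac{n-2}{4(n-1)}$. If $p=1$, then $V=\Delta U$, and an integration by parts in the first line of \eqref{Ident} again gives $\theta=\frac12$. Hence $c_{n,1}=\frac{n^2-2n-4}{4n(n-1)}$. If $n=4$, then $c_{4,p}=\frac16$ for all $p\in[2,3]$.

\medskip\noindent{\bf Remark 1.2:} For $h=k$, the function \eqref{DefM1} occurs in the work of Chen and Wang \cite{CW}. In high dimensions, and for slightly subcritical exponents, they construct solutions which blow up at suitable critical points of $\cM_{h,h}$ where $\cM_{h,h}<0$.

\section{The mass}\label{Mass}

Here we fix $x_0\in M$ and $h,k\in C^0(M)$, and write $r=d_g(x_0,\cdot)$. A {\it singular pair} at $x_0$ is a positive solution, in a punctured neighbourhood of $x_0$, of
\begin{equation}\label{Sing}
\Delta_g\bar u+h\bar u=\kappa\bar v^p\ ,\quad \Delta_g\bar v+k\bar v=0\ ,\quad
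\lim_{r\to0}r^\gamma\bar u=\lim_{r\to0}r^{n-2}\bar v=1\ .
\end{equation}
A {\it flat} singular pair is a solution of \eqref{Sing} near $0\in\R^n$, for the Euclidean metric and $h=k=0$. The flux of a singular pair is
$$\bar P(s)=\int_{r=s}\Big(2r\,\partial_r\bar u\,\partial_r\bar v-r\langle\nabla\bar u,\nabla\bar v\rangle+b\bar v\,\partial_r\bar u+a\bar u\,\partial_r\bar v+\frac{\kappa r}{p+1}\bar v^{p+1}\Big)d\sigma_g\ .$$

\begin{lem}\label{LemMass} Let $(\bar u,\bar v)$ be a singular pair. Assume that it is flat, or that $\gamma<2$. Then the limits
$$A=\lim_{r\to0}\big(\bar u-r^{-\gamma}\big)\ ,\qquad B=\lim_{r\to0}r^{n-2-\gamma}\big(\bar v-r^{2-n}\big)$$
exist, $B=0$ if $\kappa>0$, and $\bar P(s)\to-(n-2)\omega(aA+bB)$ as $s\to0$.
\end{lem}

We call $aA+bB$ the {\it mass} of the pair.

\begin{proof} Suppose that $z=o(r^{2-n})$ and $\Delta_gz=O(r^{\sigma-2})$ in a punctured ball, where $2-n<\sigma<1$ and $\sigma\ne0$. Then
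\begin{equation}\label{Elem}
|z-z_0|+r|\nabla z|=O(r^\sigma)
\end{equation}
for some constant $z_0$. Indeed $z$ differs from the Green potential of $\Delta_gz$ by a harmonic function with a removable singularity, and the gradient is controlled by scaled interior estimates.

Let $\phi=\bar u-r^{-\gamma}$ and $\psi=\bar v-r^{2-n}$. Fix $\tau>\gamma$ close to $\gamma$. We have $\Delta_g\psi=0$ in the flat case and $\Delta_g\psi=O(r^{2-n})$ in general. Under either assumption of the lemma, $\Delta_g\psi=O(r^{\tau-n})$. By \eqref{Elem},
$$|\psi-B|+r|\nabla\psi|=O(r^{\tau+2-n})\ ,$$
where we can take $B=0$ if $\kappa>0$, since then $\tau<n-2$. Next,
$$\Delta_g\phi=\kappa(\bar v^p-r^{-\gamma-2})+O(r^{-\gamma})\ ,$$
and the last term is absent in the flat case. Thus $\Delta_g\phi=O(r^{\tau-\gamma-2})$, and $|\phi-A|+r|\nabla\phi|=O(r^{\tau-\gamma})$.

For the pair $(r^{-\gamma},r^{2-n})$ the integrand of $\bar P$ is
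$$r^{1-n-\gamma}\Big(\gamma(n-2)-b\gamma-a(n-2)+\frac\kappa{p+1}\Big)\ .$$
This vanishes, because $\gamma=n-2$ if $\kappa=0$, and $\gamma=(p+1)a$ otherwise. By the above estimates the integrand for $(\bar u,\bar v)$ is therefore $-(n-2)(aA+bB+o(1))r^{1-n}$. The lemma follows.
\end{proof}

Assume now that $\gamma<2$ and that $(h,k)$ is admissible. The {\it Green pair} of $(h,k)$ at $x_0$ is
$$\cV=(n-2)\omega\,G_k(x_0,\cdot)\ ,\qquad
\cU=\begin{cases}\kappa\,G_h*\cV^p&\hbox{if }\kappa>0\ ,\\ (n-2)\omega\,G_h(x_0,\cdot)&\hbox{if }\kappa=0\ .\end{cases}$$
It is a singular pair, by \eqref{Green} and the identity $\kappa\,\Gamma*|y|^{-\gamma-2}=|y|^{-\gamma}$ for $\kappa>0$. By coercivity and removal of singularities, it is the only singular pair defined on all of $M\setminus\{x_0\}$. We set
\begin{equation}\label{DefM2}
\cM_{h,k}(x_0)=\hbox{the mass of }(\cU,\cV)\qquad(\gamma<2)\ .
\end{equation}
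The case $\kappa=0$ of \eqref{DefM2} is the case $n=3$, $p\ge3$. There $A$ and $B$ are the usual masses of $\Delta_g+h$ and $\Delta_g+k$. For $\kappa>0$, the analogue of $\cU$ in a Euclidean domain appears in Guerra \cite{Gue} and Choi and Kim \cite{CK}.

\begin{lem}\label{LemMono} Let $(t_*,+\infty)$ be the set of real $t$ for which $(h+t,k+t)$ is admissible. On this interval $t\mapsto\cM_{h+t,k+t}(x_0)$ is continuous and strictly decreasing. If $\gamma<2$, it tends to $+\infty$ as $t\to t_*$.
\end{lem}

\begin{proof} Only the case $\gamma<2$ needs a proof. For $t_*<t<t'$, the corresponding Green pairs satisfy
\begin{align*}
\cV_t-\cV_{t'}&=(t'-t)\,G_{k+t'}*\cV_t\ ,\\
\cU_t-\cU_{t'}&=G_{h+t'}*\big((t'-t)\cU_t+\kappa(\cV_t^p-\cV_{t'}^p)\big)\ .
\end{align*}
The source in the second line is positive. By the first line it is $O((t'-t)r^{\tau-\gamma-2})$, locally uniformly in $t,t'$, with $\tau$ as in the previous proof. Evaluating at $x_0$ gives $0<A_t-A_{t'}\le C(t'-t)$. If $\kappa=0$, the first line gives the same bounds for $B_t-B_{t'}$.

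Now fix $t'$ and let $t\to t_*$. One of the two first eigenvalues tends to $0$. Testing the corresponding equation against the first eigenfunction shows that $\int\cV_t\to\infty$ or $\int\cU_t\to\infty$. The Green's functions in the two formulas are bounded below, so $aA_t+bB_t\to+\infty$ in either case.
\end{proof}

\section{Pointwise estimates}\label{Point}

We fix $\delta>0$ such that $4\delta$ is less than the injectivity radius, and consider sequences $x_\al\to x_0$ in $M$ and $\mu_\al\to0$ in $(0,\infty)$. Let $d_\al=d_g(x_\al,\cdot)$ and $B_\al(t)=\{d_\al<t\}$. The associated bubble is
$$U_\al=\mu_\al^{-a}U(d_\al/\mu_\al)\ ,\qquad V_\al=\mu_\al^{-b}V(d_\al/\mu_\al)\ .$$
For $t>0$ we write $U_\al(t)=\mu_\al^{-a}U(t/\mu_\al)$, and similarly $V_\al(t)$. We pass to subsequences without comment.

\begin{lem}\label{LemConv} Let $G$ be a kernel satisfying \eqref{Green}, and let $(W_\al,\Phi_\al)$ be $(U_\al,V_\al^p)$ or $(V_\al,U_\al^q)$. Then $G*\Phi_\al\le CW_\al$ in $M$. Suppose that $s_\al=\mu_\al+d_\al(y_\al)\to0$. Let $\varphi_\al$ be uniformly bounded functions which tend to $1$ uniformly on $B_\al(Ls_\al)$ for every $L$. Then
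\begin{equation}\label{Conv}
G*(\varphi_\al\Phi_\al)(y_\al)=(1+o(1))W_\al(y_\al)\ ,\qquad G*W_\al(y_\al)=o(W_\al(y_\al))\ .
\end{equation}
When $\Phi_\al=U_\al^q$, it suffices that $\varphi_\al\to1$ uniformly on $B_\al(L\mu_\al)$ for every $L$.
\end{lem}

\begin{proof} In normal coordinates at $x_\al$, the ratio $G(y,z)/\Gamma(y-z)$ is bounded on $B_\al(2\delta)$, and it tends to $1$ as $y,z\to0$. Outside $B_\al(\delta/2)$ we have $\Phi_\al\le CW_\al(\delta)$ and $W_\al\ge C^{-1}W_\al(\delta)$. The first assertion thus follows from $W=\Gamma*\Phi$.

By Newton's theorem, $\int_{|z|>t}\Gamma\Phi\,dz\le W(t)$. For $L\ge2$ we deduce, using \eqref{Dec}, that
\begin{equation}\label{Tail}
\int_{M\setminus B_\al(Ls_\al)}G(y_\al,\cdot)\Phi_\al\,dv_g\le CW_\al(Ls_\al)\le CL^{-\nu}W_\al(y_\al)\ .
\end{equation}
The Euclidean convolution obeys the same bound. Letting $\al\to\infty$ and then $L\to\infty$ gives the first formula in \eqref{Conv}.

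Since $r^{n-2}W$ is increasing, $B_\al(2s_\al)$ contributes at most $Cs_\al^2W_\al(s_\al)$ to $G*W_\al(y_\al)$. The rest of $M$ contributes at most
$$C\int_{2s_\al}^{{\rm diam}\,M}tW_\al(t)\,dt\le Cs_\al^\nu W_\al(s_\al)\ .$$
This gives the second formula. Finally, $U^q\le CL^{-1}(1+r)^{-n-1}$ for $r\ge L$, and $\Gamma*(1+r)^{-n-1}\le CV$. So the potential of the part of $U_\al^q$ outside $B_\al(L\mu_\al)$ is at most $CL^{-1}V_\al$ everywhere, which gives the last assertion.
\end{proof}

Let $h_\al\to h$ and $k_\al\to k$ in $C^0(M)$. The limit need not be admissible. With Section \ref{Blow} in mind we allow an error term, and consider positive solutions in $M$ of
\begin{equation}\label{SysAl}
\Delta_gu_\al+h_\al u_\al=v_\al^p\ ,\qquad \Delta_gv_\al+k_\al v_\al=u_\al^q+e_\al\ .
\end{equation}
Here $e_\al$ is supported in $B_\al(\mu_\al)$, and $\|e_\al\|_\infty=o(\mu_\al^{-b-2})$. Let $r_\al\le\delta$ satisfy $r_\al/\mu_\al\to\infty$. We say that the sequence is {\it simple up to the radius $r_\al$} if
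\begin{equation}\label{Simple}
\begin{split}
&u_\al/U_\al\to1\ \hbox{ uniformly on }B_\al(L\mu_\al)\hbox{ for every }L\ ,\hbox{ and}\\
&u_\al\le CU_\al\ ,\quad v_\al\le CV_\al\ \hbox{ in }B_\al(r_\al)\ .
\end{split}
\end{equation}

\begin{prop}[Pointwise Estimates]\label{PropPoint} Assume \eqref{SysAl} and \eqref{Simple}.
\begin{enumerate}
\item[(i)] If $t_\al\to0$, then $u_\al\ge(1-o(1))U_\al$ in $B_\al(t_\al)$.
\item[(ii)] We have $(\mu_\al+d_\al)|\nabla u_\al|\le CU_\al$ where $d_\al\le r_\al/2$.
\item[(iii)] If $t_\al=o(r_\al)$, then $|u_\al-U_\al|+(\mu_\al+d_\al)|\nabla(u_\al-U_\al)|=o(U_\al)$ uniformly in $B_\al(t_\al)$.
\end{enumerate}
The same statements hold for $v_\al$ and $V_\al$.
\end{prop}

\begin{proof} Choose a constant $K>\sup_\al(\|h_\al\|_\infty+\|k_\al\|_\infty)$, and let $G=G_K$. Then
\begin{equation}\label{Rep}
v_\al=G*\big(u_\al^q+e_\al+(K-k_\al)v_\al\big)\ ,\quad u_\al=G*\big(v_\al^p+(K-h_\al)u_\al\big)\ ,
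\end{equation}
and $u_\al^q+e_\al\ge0$ for $\al$ large. Lemma \ref{LemConv} with $\varphi_\al=1_{B_\al(r_\al)}(u_\al^q+e_\al)/U_\al^q$ gives (i) for $v_\al$. We can then apply it with $\varphi_\al=\min(1,v_\al^p/V_\al^p)$ to get (i) for $u_\al$.

Let $d_\al(y_\al)=o(r_\al)$. By \eqref{Conv}, the ball $B_\al(r_\al)$ contributes $(1+o(1))V_\al(y_\al)$ to the first integral in \eqref{Rep} at $y_\al$. Pick $y'_\al$ with $d_\al(y'_\al)=r_\al/2$. Outside $B_\al(r_\al)$ we have $G(y_\al,\cdot)\le CG(y'_\al,\cdot)$. Since the source is nonnegative, the rest of the integral is at most
$$Cv_\al(y'_\al)\le CV_\al(r_\al/2)=o(V_\al(y_\al))\ .$$
Hence $v_\al/V_\al\to1$ uniformly on balls of radius $o(r_\al)$. Lemma \ref{LemConv} now applies with $\varphi_\al=1_{B_\al(r_\al)}v_\al^p/V_\al^p$, and the same argument gives $u_\al/U_\al\to1$ on such balls.

Finally, let $d_\al(y)\le r_\al/2$ and $s=\mu_\al+d_\al(y)$. On the ball of centre $y$ and radius $s/4$, the functions $u_\al$, $U_\al$, $s^2\Delta_gu_\al$ and $s^2\Delta_gU_\al$ are $O(U_\al(s))$, by \eqref{Dec} and \eqref{Simple}. After rescaling, $u_\al$ and $U_\al$ are thus bounded in $C^{1,1/2}$ on a smaller ball. This gives (ii) and, by interpolation, the gradient part of (iii). The argument for $v_\al$ is identical.
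\end{proof}

\section{The Pohozaev balance}\label{Poho}

We keep the assumptions \eqref{SysAl} and \eqref{Simple}, and suppose that $r_\al\to r_0\in[0,\delta]$. Let $\rho_\al=r_\al$ if $r_0=0$, and $\rho_\al=1$ if $r_0>0$. We normalize each component separately:
\begin{equation}\label{Resc}
\bar u_\al(y)=\frac{u_\al(\exp_{x_\al}\rho_\al y)}{U_\al(\rho_\al)}\ ,\qquad
\bar v_\al(y)=\frac{v_\al(\exp_{x_\al}\rho_\al y)}{V_\al(\rho_\al)}\ .
\end{equation}
With $R_\al=\rho_\al/\mu_\al$, the nonlinear terms in the rescaled system are $\kappa_\al\bar v_\al^p$ and $\kappa'_\al\bar u_\al^q$, where by \eqref{Lim}
$$\kappa_\al=\frac{R_\al^2V(R_\al)^p}{U(R_\al)}\to\kappa\ ,\qquad \kappa'_\al=\frac{R_\al^2U(R_\al)^q}{V(R_\al)}\to0\ .$$
Hence $(\bar u_\al,\bar v_\al)$ converges in $C^1_{loc}$ to a limit $(\bar u,\bar v)$, on $\{0<|y|<1\}$ if $r_0=0$ and on $\{0<|y|<r_0\}$ if $r_0>0$. By Proposition \ref{PropPoint}(iii), this limit is a singular pair. It is flat if $r_0=0$, and it is a singular pair of $(h,k)$ at $x_0$ if $r_0>0$.

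\begin{prop}[Balance]\label{PropBal} Let $E_\al=\int_Me_\al(r\partial_ru_\al+au_\al)\,dv_g$, where $r=d_\al$.
\begin{enumerate}
\item[(i)] Assume that $r_0=0$ and $e_\al=0$. If $\gamma\ge2$, assume also that $\cM_{h,k}(x_0)>0$. Then the mass of $(\bar u,\bar v)$ is nonpositive.
\item[(ii)] Assume that $r_0>0$. Then $E_\al=\Lambda_\al(\ell+o(1))$ for some $\Lambda_\al\ge C^{-1}\mu_\al^2$. Here $\ell=\cM_{h,k}(x_0)$ if $\gamma\ge2$, and $\ell$ is the mass of $(\bar u,\bar v)$ if $\gamma<2$.
\end{enumerate}
\end{prop}

\begin{proof} We use the Riemannian form of the identity of Mitidieri \cite{Mit} and Van der Vorst \cite{vdV}. We drop the index $\al$ from the functions in \eqref{SysAl}, and put $H=\langle\nabla u,\nabla v\rangle-F(u,v)$. Let $X$ be a vector field. Multiplying the two equations by $Xv$ and $Xu$ and integrating over $B_\al(t)$, we get
\begin{equation}\label{PohoX}
\begin{split}
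&\int_{B_\al(t)}\Big({\mathcal L}_Xg(\nabla u,\nabla v)-H\dv X+huXv+kvXu-eXu\Big)dv_g\\
&\qquad=\int_{\partial B_\al(t)}\Big(\partial_ru\,Xv+\partial_rv\,Xu-\langle X,\partial_r\rangle H\Big)d\sigma_g\ .
\end{split}
\end{equation}
Take $X=r\partial_r$, and add the two equations tested against $bv$ and $au$. For $t>\mu_\al$ this gives
\begin{equation}\label{PohoD}
P_\al(t)+E_\al=\int_{B_\al(t)}Q_\al\,dv_g\ ,
\end{equation}
where
\begin{align*}
P_\al(t)&=\int_{\partial B_\al(t)}\big(2r\,\partial_ru\,\partial_rv-rH+bv\,\partial_ru+au\,\partial_rv\big)d\sigma_g\ ,\\
Q_\al&=2(\nabla X-g)(\nabla u,\nabla v)+(n-\dv X)H+hu(Xv+bv)+kv(Xu+au)\ .
\end{align*}
Let $\Theta_\al=R_\al^{n-2}U(R_\al)V(R_\al)$. For each small $s>0$, the convergence of \eqref{Resc} gives
\begin{equation}\label{Flux}
P_\al(s\rho_\al)=\Theta_\al\big(\bar P(s)+o(1)\big)\ .
\end{equation}
The tensor $\nabla X-g$ is $O(r^2)$ and annihilates $\partial_r$. In normal coordinates,
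$$n-\dv X=\tfrac13{\rm Ric}_{x_\al}(y,y)+O(r^3)\ .$$
By \eqref{Dec} and Proposition \ref{PropPoint}(ii), we thus have $|Q_\al|\le CU_\al V_\al$ in $B_\al(r_\al/2)$.

Suppose that $\gamma<2$. Then $I(R)\le CR^nU(R)V(R)$ for $R\ge1$, by (F1). Therefore, for $\al$ large,
$$\int_{B_\al(s\rho_\al)}|Q_\al|\,dv_g\le C\mu_\al^2I(sR_\al)\le Cs^{2-\gamma}\rho_\al^2\Theta_\al\ ,$$
with $C$ independent of $s$. Divide \eqref{PohoD} by $\Theta_\al$, let $\al\to\infty$, and then let $s\to0$. By Lemma \ref{LemMass}, $E_\al/\Theta_\al$ tends to $(n-2)\omega$ times the mass of $(\bar u,\bar v)$. This proves (i). It also proves (ii), because $\Theta_\al\ge C^{-1}U(1/\mu_\al)\ge C^{-1}\mu_\al^2$ when $r_0>0$.

Suppose that $\gamma\ge2$. By \eqref{Slow} we can choose $R'_\al\to\infty$ with $R'_\al=o(R_\al)$ and $I(R'_\al)/I(R_\al)\to1$. The region $d_\al\ge\mu_\al R'_\al$ contributes $o(\mu_\al^2I(R_\al))$ to the integral of $Q_\al$ over $B_\al(s\rho_\al)$. In $B_\al(\mu_\al R'_\al)$, Proposition \ref{PropPoint}(iii) allows us to replace $(u,v)$ by the radial pair $(U_\al,V_\al)$, with an error $o(U_\al V_\al)$ in $Q_\al$. The first term of $Q_\al$ then vanishes, and ${\rm Ric}(y,y)$ has spherical mean $S_gr^2/n$. By \eqref{Const} and \eqref{Ident},
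\begin{equation}\label{Bulk}
\int_{B_\al(s\rho_\al)}Q_\al\,dv_g=2\mu_\al^2I(R_\al)\big(\cM_{h,k}(x_0)+o(1)\big)\ .
\end{equation}
In case (i) this is positive for $\al$ large. So $\bar P(s)\ge0$ for all small $s$, and Lemma \ref{LemMass} gives the conclusion. In case (ii) we have $\Theta_\al=\mu_\al^2R_\al^nU(R_\al)V(R_\al)=o(\mu_\al^2I(R_\al))$. The conclusion follows from \eqref{PohoD}--\eqref{Bulk}, with $\Lambda_\al=2\mu_\al^2I(R_\al)$.
\end{proof}

\section{Compactness}\label{Comp}

We say that a pair $(h,k)$ of continuous functions is {\it stable} if, whenever $h_\al\to h$ and $k_\al\to k$ in $C^0(M)$, every sequence of positive solutions of
\begin{equation}\label{SysSeq}
\Delta_gu_\al+h_\al u_\al=v_\al^p\ ,\qquad \Delta_gv_\al+k_\al v_\al=u_\al^q
\end{equation}
is bounded in $C^0(M)$. No bound on the energy is assumed. A subsequence then converges in $C^1(M)$. If $(h,k)$ is admissible, then $\|u_\al\|_\infty\le C\|u_\al\|_\infty^{pq}$, so the limit is a positive solution of \eqref{Sys}. Our main result is the following.

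\begin{thm}[Compactness]\label{ThmComp} Let $(M,g)$ be a closed connected manifold of dimension $n\ge3$, and let $0<p\le q$ satisfy \eqref{Hyp}. Let $(h,k)$ be admissible, and assume that the function $\cM_{h,k}$ given by \eqref{DefM1} or \eqref{DefM2} is positive in $M$. Then $(h-w,k-w)$ is stable for every continuous $w\ge0$. In particular, the set of positive solutions of \eqref{Sys} is compact in $C^1(M)^2$.
\end{thm}

The closest earlier analysis off the diagonal is that of Kim and Moon \cite{KM}. It concerns nearly critical systems in convex Euclidean domains, and assumes bounded energy, $n\ge4$ and $p>\max(1,\frac3{n-2})$. The idea of applying a Pohozaev identity at the radius where a bubble stops being dominant comes from \cite{Sch,LZ,Dru,DH2}. We apply it only to the highest bubble. Any other concentration would carry a share of $\int u_\al^q$ at least comparable to that of this bubble, and so would be visible from it. For this reason we need no selection of concentration points.

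\medskip The proof is by contradiction and takes four steps. Let $h_\al\to h-w$ and $k_\al\to k-w$, and let $(u_\al,v_\al)$ be positive solutions of \eqref{SysSeq} with $\|u_\al\|_\infty+\|v_\al\|_\infty\to\infty$. Put
$$N(u,v)=u^{1/a}+\big(v/V(0)\big)^{1/b}\ .$$
Let $x_\al\to x_0$ be maximum points of $N(u_\al,v_\al)$, and define $\mu_\al$ by $\max N(u_\al,v_\al)=2/\mu_\al$. Then $\mu_\al\to0$, and
\begin{equation}\label{Top}
u_\al\le C\mu_\al^{-a}\quad\hbox{in }M\ .
\end{equation}
Let $r_\al$ be the supremum of the $t\in(0,\delta]$ such that $u_\al\le2U_\al$ and $v_\al\le2V_\al$ in $B_\al(t)$. Of the hypothesis on $\cM_{h,k}$ we use only that $\cM_{h,k}(x_0)>0$. When $\gamma\ge2$, this implies that $\cM_{h-w,k-w}(x_0)>0$.

\begin{Step}\label{Step1} We have $r_\al/\mu_\al\to\infty$, and the sequence is simple up to the radius $r_\al$.
\end{Step}

\begin{proof}[Proof of Step \ref{Step1}] The pairs $(\mu_\al^au_\al,\mu_\al^bv_\al)(\exp_{x_\al}\mu_\al y)$ are bounded. They converge in $C^1_{loc}(\R^n)$ to a nonnegative solution of \eqref{LE} for which $N$ attains its maximum, equal to $2$, at the origin. If one component vanished identically, so would the other. Both are therefore positive, and hence smooth. By (F2) the limit is a translate of a dilate of $(U,V)$. The position and the value of the maximum of $N$ force it to be $(U,V)$.
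\end{proof}

\begin{Step}\label{Step2} Assume that $r_\al\to0$. Then the limit of \eqref{Resc} is $(r^{-\gamma},r^{2-n})$ in $\{0<|y|<1\}$, and
\begin{equation}\label{NoEn}
\int_{B_\al(4r_\al)\setminus B_\al(r_\al/4)}u_\al^{q+1}\,dv_g\to0\ .
\end{equation}
\end{Step}

\begin{proof}[Proof of Step \ref{Step2}] By Proposition \ref{PropPoint}(i), the functions $\phi=\bar u-r^{-\gamma}$ and $\psi=\bar v-r^{2-n}$ are nonnegative. In the unit ball $\psi$ is harmonic. By Lemma \ref{LemMass}, $\phi$ is continuous there, and it is superharmonic because
$$\Delta\phi=\kappa\big((r^{2-n}+\psi)^p-r^{(2-n)p}\big)\ge0\ .$$
By Proposition \ref{PropBal}(i) the mass is nonpositive. Hence $\phi(0)=0$, and also $\psi(0)=0$ if $\kappa=0$. The strong maximum principle gives $\phi\equiv0$, and $\psi\equiv0$ if $\kappa=0$. If $\kappa>0$, then $\psi\equiv0$ follows from the displayed equation.

Let $d_\al(y_\al)=r_\al/2$. We have just shown that $v_\al(y_\al)=(1+o(1))V_\al(y_\al)$. By Lemma \ref{LemConv}, the part of $u_\al^q$ in $B_\al(r_\al/4)$ already contributes $(1+o(1))V_\al(y_\al)$ to the first integral in \eqref{Rep}. All other contributions are nonnegative. By \eqref{Green} it follows that
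$$\int_{B_\al(4r_\al)\setminus B_\al(r_\al/4)}u_\al^q\,dv_g=o\big(r_\al^{n-2}V_\al(r_\al)\big)=o(\mu_\al^a)\ .$$
Together with \eqref{Top}, this gives \eqref{NoEn}.
\end{proof}

\begin{Step}\label{Step3} No subsequence of $(r_\al)$ tends to $0$.
\end{Step}

\begin{proof}[Proof of Step \ref{Step3}] Suppose that $r_\al\to0$. In $\Omega=\{\frac14<|y|<4\}$ put
$$(\tilde u_\al,\tilde v_\al)(y)=(r_\al^au_\al,r_\al^bv_\al)(\exp_{x_\al}r_\al y)\ .$$
These pairs solve systems of the form \eqref{Sys}, with metrics tending to the Euclidean one and potentials tending to $0$. By \eqref{NoEn}, $\tilde u_\al\to0$ in $L^{q+1}(\Omega)$.

We first check that they are locally bounded in $\Omega$. Otherwise the maximum of ${\rm dist}(\cdot,\partial\Omega)N(\tilde u_\al,\tilde v_\al)$ tends to infinity. Rescale around a maximum point so that $N=1$ there. Then $N\le2$ on balls whose radii tend to infinity. In the limit we get a nonzero nonnegative solution of \eqref{LE}. Its first component vanishes, because the $L^{q+1}$-norm is scale invariant, and this is absurd.

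Next let $\eta_\al=R_\al^aU(R_\al)$ and $\varepsilon_\al=R_\al^bV(R_\al)$, where $R_\al=r_\al/\mu_\al$. Thus $\tilde u_\al=\eta_\al\bar u_\al$ and $\tilde v_\al=\varepsilon_\al\bar v_\al$. By (F1) and \eqref{Lim},
$$\varepsilon_\al\to0\ ,\qquad \varepsilon_\al^p\le C\eta_\al\ ,\qquad \eta_\al^q\le C\varepsilon_\al\ .$$
Both components are positive supersolutions, of sizes $O(\eta_\al)$ and $O(\varepsilon_\al)$ on $\{|y|=\frac12\}$. The weak Harnack inequality \cite[Theorem 8.18]{GT} bounds their norms in $L^1(\Omega)$ by $C\eta_\al$ and $C\varepsilon_\al$. For $\Omega'\Subset\Omega''\Subset\Omega$, interior estimates then give
$$\sup_{\Omega'}\tilde u_\al\le C\Big(\eta_\al+\sup_{\Omega''}\tilde v_\al^p\Big)\ ,\qquad
\sup_{\Omega'}\tilde v_\al\le C\Big(\varepsilon_\al+\sup_{\Omega''}\tilde u_\al^q\Big)\ .$$
Consequently a local bound $\tilde v_\al=O(\varepsilon_\al^\sigma)$ in $\Omega$ improves to the local bound $\tilde v_\al=O(\varepsilon_\al+\varepsilon_\al^{pq\sigma})$. Such a bound holds with $\sigma=\frac1{n+1}$, because $\tilde v_\al$ is locally uniformly Lipschitz and is $O(\varepsilon_\al)$ in $L^1$. Since $pq>1$, finitely many iterations give $\tilde v_\al=O(\varepsilon_\al)$, and then $\tilde u_\al=O(\eta_\al)$, locally in $\Omega$.

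It follows that $(\bar u_\al,\bar v_\al)$ converges in $C^1_{loc}(\{0<|y|<4\})$ to a flat singular pair. By Step \ref{Step2} and unique continuation for harmonic functions, applied first to $\psi$ and then to $\phi$, the limit is $(r^{-\gamma},r^{2-n})$ in this whole set. So $u_\al/U_\al$ and $v_\al/V_\al$ tend to $1$ uniformly on $\partial B_\al(r_\al)$. Since $r_\al<\delta$, however, one of these ratios equals $2$ somewhere on this sphere. This is a contradiction.
\end{proof}

\begin{Step}\label{Step4} If $\gamma<2$ and $r_\al\to r_0>0$, the mass of the limit of \eqref{Resc} is at least $\cM_{h,k}(x_0)$.
\end{Step}

\begin{proof}[Proof of Step \ref{Step4}] We regard $\bar u_\al=u_\al/U_\al(1)$ and $\bar v_\al=v_\al/V_\al(1)$ as functions on $M$. Fix $t>0$, and let $(\cU,\cV)$ be the Green pair of $(h+t,k+t)$ at $x_0$. For $\al$ large,
$$(\Delta_g+k+t)\bar v_\al\ge0\ ,\qquad (\Delta_g+h+t)\bar u_\al\ge\kappa_\al\bar v_\al^p\quad\hbox{in }M\ .$$
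Let $\lambda\in(0,1)$. For $s$ small and then $\al$ large, we have $\kappa_\al\ge\lambda\kappa$, and $\bar u_\al\ge\lambda\cU$ and $\bar v_\al\ge\lambda\cV$ on the sphere of centre $x_0$ and radius $s$. Outside this sphere the maximum principle gives first $\bar v_\al\ge\lambda\cV$, and then $\bar u_\al\ge\lambda^{p+1}\cU$. Letting $\al\to\infty$, $s\to0$ and $\lambda\to1$, we get $\bar u\ge\cU$ and $\bar v\ge\cV$. The mass of $(\bar u,\bar v)$ is thus at least $\cM_{h+t,k+t}(x_0)$. We conclude by letting $t\to0$ and using Lemma \ref{LemMono}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmComp}] By Steps \ref{Step1} and \ref{Step3}, Proposition \ref{PropBal}(ii) applies, with $E_\al=0$ and with limit potentials $(h-w,k-w)$. Hence $\ell=0$. If $\gamma\ge2$, then $\ell=\cM_{h,k}(x_0)+w(x_0)>0$. If $\gamma<2$, then $\ell\ge\cM_{h,k}(x_0)>0$ by Step \ref{Step4}. Both cases are impossible, and the theorem follows.
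\end{proof}

The case $p=1$ gives a result on fourth order equations of Paneitz type. These were studied by Hebey, Robert and Wen \cite{HRW} and Hebey and Robert \cite{HR}, for conformally flat metrics and solutions of bounded energy. In the range below, neither assumption is needed.

\begin{cor}\label{CorPan} Let $n\ge6$. Let $\beta,\sigma>0$ be constants with $\sigma\le\beta^2/4$ and $\beta<\frac{n^2-2n-4}{2n(n-1)}S_g$ in $M$. Then the positive solutions of
$$\Delta_g^2u+\beta\Delta_gu+\sigma u=u^{\frac{n+4}{n-4}}$$
form a compact subset of $C^4(M)$.
\end{cor}

\begin{proof} The operator factors as $(\Delta_g+k)(\Delta_g+h)$, where $h,k$ are positive constants with sum $\beta$. The function $v=\Delta_gu+hu$ is positive by the maximum principle. By Remark 1.1, $\cM_{h,k}=c_{n,1}S_g-\beta/2>0$. It remains to apply Theorem \ref{ThmComp} and elliptic regularity.
\end{proof}

\section{Existence and uniqueness}\label{Exist}

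The a priori bounds give solutions whether or not $h=k$. We use the fixed point index in cones, as de Figueiredo, Lions and Nussbaum \cite{FLN} did for subcritical equations.

\begin{thm}[Existence]\label{ThmEx} Under the assumptions of Theorem \ref{ThmComp}, the system \eqref{Sys} has a positive solution. The positive solutions have total fixed point index $-1$ for the map $(u,v)\mapsto(G_h*v^p,G_k*u^q)$.
\end{thm}

\begin{proof} On the cone of nonnegative pairs in $C^0(M)^2$ consider the compact maps
$${\mathcal T}_{t,\tau}(u,v)=\big(G_h*(v^p+tu+\tau),\,G_k*(u^q+tv)\big)\ ,\qquad t,\tau\ge0\ .$$
For $0\le s\le1$, a fixed point of $s{\mathcal T}_{0,0}$ satisfies $\|u\|_\infty\le C\|v\|_\infty^p\le C'\|u\|_\infty^{pq}$. So ${\mathcal T}_{0,0}$ has index $1$ on small balls. A nonzero fixed point of ${\mathcal T}_{t,0}$ is a positive solution for the potentials $(h-t,k-t)$. Fix $t_1$ larger than the first eigenvalue of $\Delta_g+h$. By Theorem \ref{ThmComp}, these fixed points are uniformly bounded for $0\le t\le t_1$. Testing against the first eigenfunction shows that ${\mathcal T}_{t_1,\tau}$ has no fixed point if $\tau>0$. Thus ${\mathcal T}_{0,0}$ has index $0$ on large balls, and the theorem follows by additivity.
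\end{proof}

For the scalar equation, the next result is due to Brezis and Li \cite{BL} when $n=3$, and follows from Druet's bounds \cite{Dru} when $n\ge4$ and $S_g>0$. For systems, every dimension has a range of exponents, namely $p<\frac4{n-2}$, in which no curvature assumption is needed.

\begin{thm}[Uniqueness]\label{ThmUn} Assume that $\gamma<2$, or that $S_g>0$ in $M$. There is $\lambda_0>0$ such that, for all constants $h,k\in(0,\lambda_0)$, the only positive solution of \eqref{Sys} is the constant one.
\end{thm}

\begin{proof} Let $(u_\al,v_\al)$ solve \eqref{SysSeq} for positive constants $h_\al,k_\al\to0$. At any given point $x_0$ we have $\cM_{\lambda,\lambda}(x_0)>0$ for small $\lambda>0$, by \eqref{DefM1} or by Lemma \ref{LemMono}. The proof of Theorem \ref{ThmComp} uses positivity only at the limit $x_0$ of the maximum points. Taking $h=k=w=\lambda$ in that proof, we see that the sequence is bounded. Integrating the limit system then shows that it tends to $0$ uniformly.

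We drop the index $\al$, and write $\hat u,\hat v$ for the mean values of $u,v$. The weak Harnack inequality gives $\hat u\le C\min u$ and $\hat v\le C\min v$. Integrating the equations, we deduce that $\hat v^p\le Ch\hat u$ and $\hat u^q\le Ck\hat v$. Elliptic estimates give
$$\max u\le C(\hat u+\max v^p)\ ,\qquad \max v\le C(\hat v+\max u^q)\le C'(\hat v+\max v^{pq})\ .$$
Since $pq>1$ and $v\to0$, it follows that $v$ is comparable to $\hat v$, and then that $u$ is comparable to $\hat u$. Testing the equations against $u-\hat u$ and $v-\hat v$, and using the Poincar\'e inequality, we get
$$\|u-\hat u\|_2\le C\hat v^{p-1}\|v-\hat v\|_2\ ,\qquad \|v-\hat v\|_2\le C\hat u^{q-1}\|u-\hat u\|_2\ .$$
As $\hat v^{p-1}\hat u^{q-1}\le Chk\to0$, both functions are constant for $\al$ large.
\end{proof}

\section{Blow-up at the threshold}\label{Blow}

We finally show that stability fails as soon as $\cM_{h,k}$ vanishes at one point. Scalar examples in which the potential is perturbed so as to produce blow-up can be found in Druet and Hebey \cite{DH1}. We call $x_0$ a {\it centre of symmetry} if some isometry of $M$ fixes $x_0$, has differential $-{\rm Id}$ at $x_0$, and preserves $h$ and $k$.

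\begin{thm}[Blow-up]\label{ThmBlow} Let $(h,k)$ be admissible, and let $\cM_{h,k}(x_0)=0$. Assume that $p>\frac3{n-2}$ and $n\ge4$, or that $x_0$ is a centre of symmetry. Then there are $h_\al\to h$ and $k_\al\to k$ in $C^0(M)$, and positive solutions of \eqref{SysSeq}, such that $u_\al(x_0)\to\infty$ and $\int_Mu_\al^{q+1}dv_g$ is bounded. The same conclusion holds if $n=3$ and $p>3$.
\end{thm}

\begin{proof} We take $x_\al=x_0$ and any sequence $\mu=\mu_\al\to0$, and work in normal coordinates at $x_0$. In the symmetric case we use only even functions on $\R^n$, and the indices $j\ge1$ below are omitted. Otherwise we assume at first that $p>\frac3{n-2}$ and $n\ge4$, so that $\gamma>1$. The case $n=3$ is treated at the end.

\medskip\noindent(i) {\it The Euclidean problem.} Let $Y$ be the space of continuous functions on $\R^n$ with $\|f\|=\sup(1+r)^{n+1}|f|<\infty$. Since $|\Gamma*f|\le C\|f\|V$, the map
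$$T(f)=\big(\Gamma*(\Gamma*f)^p\big)^q$$
is well defined and smooth near its fixed point $U^q\in Y$. Its derivative there is
$$T'f=qU^{q-1}\,\Gamma*\big(pV^{p-1}\,\Gamma*f\big)\ .$$
This operator is compact, by interior estimates and the bound $|T'f|\le C\|f\|(1+r)^{-n-2}$. By (F3), the kernel of ${\rm Id}-T'$ has dimension at most $n+1$. Put $Z_0=rU'+aU$ and $Z_j=\partial_jU$. The linearized equations and Fubini's theorem give $\int Z_j(f-T'f)\,dy=0$ for $0\le j\le n$. By the Fredholm alternative, these conditions characterize the range of ${\rm Id}-T'$.

Choose smooth functions $\zeta_j$ supported in the unit ball with $\int\zeta_iZ_j\,dy=\delta_{ij}$, and a closed complement $Y_1$ of the kernel. Then
$${\mathcal L}(\varphi,\xi)=\varphi-T'\varphi-\sum_j\xi_j\zeta_j$$
is an isomorphism from $Y_1\times\R^{n+1}$ onto $Y$.

\medskip\noindent(ii) {\it The problem on $M$, up to multipliers.} Fix $\epsilon>0$ such that $(h-2\epsilon,k-2\epsilon)$ is admissible, and let $\Pi$ be the projection of $\R$ onto $[-\epsilon,\epsilon]$. Let $\chi$ be a radial cut-off function, equal to $1$ in $B_\al(\delta)$ and supported in $B_\al(2\delta)$. For $(\varphi,\xi)$ in a small fixed ball we put
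\begin{equation}\label{Ansatz}
t=\Pi(\mu^{-2}\xi_0)\ ,\quad v=G_{k+t}*\big(\chi\,\mu^{-b-2}(U^q+\varphi)(\cdot/\mu)\big)\ ,\quad u=G_{h+t}*v^p\ ,
\end{equation}
and $T_\mu(\varphi,\xi)(y)=\chi(\mu y)\big(\mu^au(\mu y)\big)^q$. By \eqref{Green} and the proof of Lemma \ref{LemConv},
\begin{equation}\label{Glob}
C^{-1}V_\al\le v\le CV_\al\ ,\qquad 0<u\le CU_\al\quad\hbox{in }M\ .
\end{equation}
By \eqref{Green} and \eqref{Tail}, $T_\mu(\varphi,\xi)-T(U^q+\varphi)$ tends to $0$ on bounded subsets of $\R^n$, uniformly in $(\varphi,\xi)$. Both terms are $O((1+r)^{-n-2})$, so the convergence holds in $Y$. The map
$$(\varphi,\xi)\mapsto{\mathcal L}^{-1}\big(T_\mu(\varphi,\xi)-U^q-T'\varphi\big)$$
is continuous and compact, and its values have norm at most $C\|\varphi\|^2+o(1)$. By Schauder's theorem it has a fixed point, which tends to $0$ with $\mu$. At the fixed point we have $U^q+\varphi=T_\mu(\varphi,\xi)+\sum\xi_j\zeta_j$. Therefore $(u,v)$ solves \eqref{SysAl} with
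$$h_\al=h+t\ ,\quad k_\al=k+t+(1-\chi^2)\frac{u^q}v\ ,\quad e_\al=\mu^{-b-2}\sum_j\xi_j\zeta_j(\cdot/\mu)\ .$$
The last term in $k_\al$ tends to $0$ uniformly, by \eqref{Glob} and \eqref{Lim}. We may assume that $t\to t_0$. The sequence is then simple up to the radius $\delta$.

\medskip\noindent(iii) {\it The multipliers are $o(\mu^2)$.} For $j\ge1$, apply \eqref{PohoX} on $B_\al(\delta/2)$ with $X=\partial_j$. The boundary term is $O(U(1/\mu))$, which is $o(\mu)$ because $\gamma>1$. Also
$$\int_M e_\al\,\partial_ju\,dv_g=\mu^{-1}\big(\xi_j+o(|\xi|)\big)\ .$$
Both ${\mathcal L}_Xg$ and $\dv X$ are linear in the coordinates up to $O(r^2)$. The remaining integrand is thus bounded by $CU_\al V_\al/(\mu+r)$. As $UV/(1+r)\in L^1(\R^n)$, dominated convergence shows that its integral, divided by $\mu$, tends to the integral over $\R^n$ of an odd function, that is, to $0$. Hence
\begin{equation}\label{Xij}
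\xi_j=o\big(\mu^2+|\xi_0|\big)\quad\hbox{for }j\ge1\ .
\end{equation}
Next, $E_\al=\xi_0+o(|\xi|)$. If $\gamma<2$, then by \eqref{Glob} the limit of \eqref{Resc} is a singular pair on all of $M\setminus\{x_0\}$, so it is the Green pair of $(h+t_0,k+t_0)$. For all $\gamma$, Proposition \ref{PropBal}(ii) and \eqref{Xij} therefore give
\begin{equation}\label{Xi0}
(1+o(1))\,\xi_0=\Lambda_\al\big(\cM_{h+t_0,k+t_0}(x_0)+o(1)\big)\ .
\end{equation}
Suppose that $t_0\ne0$. By \eqref{Ansatz} the left side of \eqref{Xi0} has the sign of $t_0$ for $\al$ large, while by Lemma \ref{LemMono} the right side has the opposite sign. So $t_0=0$, which means that $\xi_0=o(\mu^2)$. By \eqref{Xij}, $\xi=o(\mu^2)$, and thus $e_\al/v\to0$ uniformly. Replacing $k_\al$ by $k_\al-e_\al/v$, we obtain the required solutions of \eqref{SysSeq}. The energy bound follows from \eqref{Glob}.

\medskip\noindent(iv) {\it The case $n=3$, $p>3$.} Now $\gamma=1$, the function $r^2UV$ has a positive limit, and the integral of $UV/(1+r)$ diverges logarithmically. Let $L=\log(1/\mu)$. In \eqref{Ansatz} we add to the potential $k+t$ the continuous function
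$$w_\mu(x)=\frac13\sum_{j=1}^3\tau_j\,\frac{x_j}{\mu+r}\,\chi\big(x/\sqrt\mu\big)\ ,\qquad \tau_j=\Pi\big(\xi_j/(\mu^2L)\big)\ .$$
Since $|w_\mu|\le\epsilon$, \eqref{Green} still holds uniformly and (ii) is unchanged, except that $k_\al$ now contains $w_\mu$. This term is bounded and is supported in a ball of radius $O(\sqrt\mu)$. The proof of Proposition \ref{PropPoint} uses only a uniform bound on the potentials. For $\gamma<2$, the proof of Proposition \ref{PropBal} uses in addition only their convergence away from $x_0$. So both propositions remain valid, and $\Lambda_\al$ is of order $\mu$.

We return to \eqref{PohoX} with $X=\partial_j$. The boundary term is $O(\mu)$, and the region $r\ge1/L$ contributes $O(\mu\log L)$. Where $r<1/L$ we use Proposition \ref{PropPoint}(iii). The terms considered in (iii) above contribute $o(\mu L)$, by oddness. The new term is
$$\int_M w_\mu v\,\partial_ju\,dv_g=-\mu L\big(c\,\tau_j+o(1)\big)$$
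with a constant $c>0$, because $r^3VU'$ has a negative limit. Hence
\begin{equation}\label{Xi3}
\xi_j+c\,\mu^2L\,\tau_j=o(\mu^2L)+o(|\xi|)\quad\hbox{for }j\ge1\ .
\end{equation}
The two terms on the left have the same sign, so $\xi_j=o(\mu^2L+|\xi_0|)$. As $\mu^2L=o(\Lambda_\al)$, \eqref{Xi0} still holds, and it gives $t_0=0$ and $\xi_0=o(\mu^2)$ as before. Then \eqref{Xi3} gives $\xi_j=o(\mu^2L)$ and $\tau_j\to0$.

To absorb $e_\al$ we need the stronger bound $\xi_j=o(\mu^2)$. The only property of $\tau_j$ used so far is that it is a continuous function of $\xi_j$, with values in $[-\epsilon,\epsilon]$ and with the sign of $\xi_j$. We may therefore run the same argument with $\tau_j=\Pi(\mu^{-2}\xi_j)$. It again gives $\tau_j\to0$, which now means that $\xi_j=o(\mu^2)$. Thus $w_\mu$ and $e_\al/v$ both tend to $0$ uniformly, and we conclude as in (iii).
\end{proof}

\begin{cor}\label{CorIff} Let $n\ge3$ and $p>\frac3{n-2}$, and let $(h,k)$ be admissible. Then $(h-w,k-w)$ is stable for every continuous $w\ge0$ if and only if $\cM_{h,k}>0$ in $M$.
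\end{cor}

\begin{proof} One direction is Theorem \ref{ThmComp}. Conversely, suppose that $\cM_{h,k}(x_0)\le0$. By Theorem \ref{ThmBlow} it suffices to find $w\ge0$ such that $(h-w,k-w)$ is admissible and $\cM_{h-w,k-w}(x_0)=0$. If $\gamma<2$, Lemma \ref{LemMono} provides a constant $w$. If $\gamma\ge2$, take $0\le w\le w(x_0)=-\cM_{h,k}(x_0)$, with support so small that coercivity is preserved.
\end{proof}

\medskip\noindent{\bf Remark 7.1:} With constant potentials, every point of a round sphere or of a flat torus is a centre of symmetry. By Theorem \ref{ThmBlow} and Lemma \ref{LemMono}, the strict inequality in Theorem \ref{ThmComp} therefore cannot be relaxed when $p\le\frac3{n-2}$ either. For these exponents we do not know whether blow-up can be produced at an arbitrary zero of $\cM_{h,k}$.

\end{document}
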